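\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage[margin=2.4cm]{geometry}
\def\F{{\cal F}}
\def\DRV{\Delta_R^V}
\begin{document}

\title{Quark Mixing and CKM Unitarity at Order $Z\alpha^2$\\[4pt]
\large The nuclear Coulomb field and the first-row deficit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sharpest unitarity test of the Cabibbo-Kobayashi-Maskawa (CKM) matrix
takes $|V_{ud}|$ from superallowed nuclear $\beta$-decay. This article
derives the radiative correction of order $Z\alpha^2$ to these decays from
one rule: apart from vacuum polarization, a fast positron responds to the
mean of the parent and daughter charges. The formula used in the standard
data survey is found to exceed the result by $(\pi^2/6-1)Z\alpha^2$, even
within its own nuclear model. Correcting this, and estimating the effect of
the spatial distribution of the decaying nucleon, raises $|V_{ud}|$ from
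0.97373(31) to 0.97432(32). The deviation from unitarity drops from
0.0015(7) to 0.0004(7).
\end{abstract}

\section{Introduction}

With three generations of quarks, the couplings of the up quark to the
$d$, $s$ and $b$ quarks must satisfy
\begin{equation}
|V_{ud}|^2+|V_{us}|^2+|V_{ub}|^2=1-\Delta
\end{equation}
with $\Delta=0$. In 2003, Abele {\it et al.}~\cite{Abele} found
$\Delta=0.0031(14)$ from nuclear decays and $0.0076(28)$ from neutron
decay. All inputs have since been revised, but a deficit remains. The survey
of Hardy and Towner~\cite{HT} gives $|V_{ud}|=0.97373(31)$. With
$|V_{us}|=0.22431(85)$~\cite{PDG}, this means $\Delta=0.0015(7)$.

The survey contains a radiative correction of order $Z\alpha^2$, where $Z$
is the charge of the daughter nucleus. It amounts to 0.2--0.5\%, more than
$\Delta$ itself, and goes back to Sirlin and Zucchini and to Jaus and
Rasche~\cite{Sirlin}. Effective field theory (EFT) splits it into a
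long-distance and a short-distance part. The first was calculated by Cao,
Hill, Plestid and Vander Griend~\cite{Cao} and by Crosas and
Mereghetti~\cite{CM}. Both groups noted that their constant terms differ
from the old ones, as is to be expected for a different short-distance
regulator. Cao {\it et al.} kept the old total at this order, called for the
short-distance part to be revisited, and found that higher orders increase
the deficit.

Short-distance operators of order $\alpha^2$ were derived by Cirigliano
{\it et al.}~\cite{EFT} and have now been evaluated in
nuclei~\cite{CW,Novario,Wu}. The work closest to the present one is that of
Novario {\it et al.}~\cite{Novario}. They obtain $|V_{ud}|=0.97409$ when the
$\alpha^2$ and energy-dependent terms come from the EFT, and 0.97369 when
they come from the survey. They quote the average, $0.9739(6)$, with an error
set by unknown two-nucleon contact terms.

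This article shows that the two treatments are not equally valid, because
the traditional $Z\alpha^2$ term is too large. Section 2 gives the
consequence for $|V_{ud}|$. Section 3 contains the derivation. Its new
elements are a relation between the rates for charges $Z$ and $-Z-1$, valid
to all orders, and a reduction of the short-distance part to an
electrostatic problem that is solved in closed form. Section 4 returns to
the unitarity sum. The QED results are exact in the limits stated, whereas
the nuclear matrix element is a model estimate. The gain is the removal of a
bias of almost two standard deviations. The total error is not reduced.

\section{$|V_{ud}|$ from superallowed $0^+\to0^+$ beta decay}

The ten best-known superallowed transitions yield, after the revision
described below,
\begin{equation}
\overline{\F t}=3068.5\pm1.9\ {\rm s},\qquad |V_{ud}|=0.97432\pm0.00032 .
\label{main}
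\end{equation}
Here, in the convention of the survey and with its inner correction
$\DRV=2.454(19)\%$,
\begin{equation}
\F t\equiv ft\,(1+\delta_R')(1+\delta_{NS}-\delta_C)
=\frac{2912.95\ {\rm s}}{|V_{ud}|^2}.
\end{equation}
The rate function $f$ is calculated in the Coulomb field of the daughter
nucleus. The measured $ft$-values, the isospin correction $\delta_C$ and the
energy-independent part of $\delta_{NS}$ are taken over from
Ref.~\cite{HT}. Two terms are replaced.

The first is the $Z\alpha^2$ part $\delta_2$ of $\delta_R'$. Let $E$ be the
positron energy, $E_0$ its end point, $m$ its mass, and $R$ the radius of the
uniformly charged sphere equivalent to the daughter. For static nucleons
and $m\ll E\ll1/R$, section 3 gives
\begin{equation}
\delta_2=Z\alpha^2\left[\frac{11}{4}-\frac{\pi^2}{6}-\gamma_E-\ln(2ER)+c\right]
+Z\alpha^2\left[\frac89-\frac23\ln\frac{2E}{m}\right].
\label{d2}
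\end{equation}
The second bracket is vacuum polarization, $\gamma_E$ is Euler's constant,
and $c$ is a nuclear matrix element. The traditional formula corresponds to
$c_S=1/12+\pi^2/6=1.728$. It describes a decay at the centre of the nucleus,
for which the correct value is $13/12$. A decaying nucleon away from the
centre lowers $c$ further.

The second is the energy-dependent part of $\delta_{NS}$. Following
Gorchtein~\cite{Gorchtein}, the survey uses
$\delta_{NS,E}=0.8\times10^{-4}\,Q_{EC}/{\rm MeV}$ with an error of 100\%.
In the EFT this term takes the form $b\,\alpha RE_0$. The number $b$ depends
on the same nuclear correlations as $c$, so the two must be evaluated
together. The relative change of each $\F t$-value is then
\begin{equation}
\epsilon=(c-c_S)\,Z\alpha^2+b\,\alpha RE_0-\delta_{NS,E}.
\label{eps}
\end{equation}

Table~\ref{models} lists $c$ and $b$ in four limiting models. The decaying
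nucleon is spread over the nuclear volume or confined to the surface. The
charge distribution is either rigid or made of independent protons. Although
$c$ and $b$ vary widely, they do so in opposite directions, and $\epsilon$
stays within 12\% of its mean. I adopt the mean of the four models,
$c=0.340$ and $b=0.246$.

\begin{table}[ht]
\centering
\caption{The constants of Eq.~(\ref{eps}), derived in section 3.4. The
average $\bar\epsilon$ uses the weights of Table~\ref{ft}, for which
$Z\alpha^2$, $\alpha RE_0$ and $\delta_{NS,E}$ average to 8.79, 8.11 and
4.43 in units of $10^{-4}$.}
\label{models}
\medskip
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|r|c|c|}
\hline
Charge & Decay in & $c$ & $b$ & $10^4\,\bar\epsilon$\\
\hline
rigid & volume & $61/630=0.097$ & $3/7$ & $-15.3$\\
rigid & surface & $-2/15=-0.133$ & $5/9$ & $-16.3$\\
independent & volume & $9/4-2\ln2-61/630=0.767$ & 0 & $-12.9$\\
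independent & surface & $121/60-2\ln2=0.630$ & 0 & $-14.1$\\
\hline
\end{tabular}
\end{table}

Table~\ref{ft} applies $\epsilon$ together with the shift $\epsilon_L$ from
Table 2 of Ref.~\cite{Cao}. The latter collects higher-order long-distance
terms and leaves $\delta_2$ unchanged, so nothing is counted twice. The
weighted average is 3072.1~s for the survey values, 3073.0~s with
$\epsilon_L$, and 3068.5~s with both shifts. The $\chi^2$ rises from 5.0 in
the survey to 8.3, for nine degrees of freedom. The values thus remain
consistent with a conserved vector current.

\begin{table}[ht]
\centering
\caption{Revised $\F t$-values. The five middle columns are in units of
$10^{-4}$. The values of $E_0$ and $R=\sqrt{10}/\Lambda$ are from Table 1 of
Ref.~\cite{Cao}. The weights follow from the errors in the third column.}
\label{ft}
\medskip
\begin{tabular}{|l|r|c|rrrrr|c|}
\hline
Parent & $Z$ & $\F t$ (s) \cite{HT} & $Z\alpha^2$ & $\alpha RE_0$ &
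$\delta_{NS,E}$ & $\epsilon$ & $\epsilon_L$ & new $\F t$ (s)\\
\hline
$^{10}$C   & 5 & 3075.7(44) & 2.66 & 1.62 & 1.5 & $-4.8$  & 0.7 & 3074.4\\
$^{14}$O   & 7 & 3070.2(19) & 3.73 & 2.83 & 2.3 & $-6.7$  & 1.2 & 3068.5\\
$^{26m}$Al & 12& 3072.4(11) & 6.39 & 5.39 & 3.4 & $-10.9$ & 1.9 & 3069.6\\
$^{34}$Cl  & 16& 3071.6(18) & 8.52 & 7.81 & 4.4 & $-14.3$ & 2.7 & 3068.0\\
$^{34}$Ar  & 17& 3075.1(31) & 9.05 & 8.98 & 4.8 & $-15.2$ & 2.9 & 3071.3\\
$^{38m}$K  & 18& 3072.9(20) & 9.59 & 8.99 & 4.8 & $-15.9$ & 3.2 & 3069.0\\
$^{42}$Sc  & 20& 3071.7(20) & 10.65& 9.91 & 5.1 & $-17.5$ & 3.7 & 3067.5\\
$^{46}$V   & 22& 3074.3(20) & 11.72& 11.27& 5.6 & $-19.1$ & 4.2 & 3069.7\\
$^{50}$Mn  & 24& 3071.1(16) & 12.78& 12.44& 6.1 & $-20.8$ & 4.8 & 3066.2\\
$^{54}$Co  & 26& 3070.4(25) & 13.85& 13.63& 6.6 & $-22.5$ & 5.5 & 3065.2\\
\hline
\end{tabular}
\end{table}

The mean shift is $\bar\epsilon=-14.6\times10^{-4}$. In units of $10^{-4}$,
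the step from $c_S$ to $13/12$ contributes $-5.7$. This part needs no new
nuclear input and by itself raises $|V_{ud}|$ by 0.00028. The step from
$13/12$ to 0.340 contributes $-6.5$, and the energy-dependent term $-2.4$.

I assign three errors to $\bar\epsilon$. They are estimates, not bounds.
\begin{itemize}
\item For nuclear structure I take the full spread of Table~\ref{models},
$3.4\times10^{-4}$. This is meant to cover also the diffuse surface, the
nucleon size and spin-dependent correlations, which the models omit.
\item The survey's $\delta_2$ contains nucleon recoil terms, which I retain.
They make up most of the short-distance term tabulated in Ref.~\cite{Cao}
(see section 3.3). I take half of its average, $2.8\times10^{-4}$.
\item Equation (\ref{d2}) neglects terms of order $Z\alpha^2m^2/E^2$. Over
the spectra this parameter averages to about $10^{-4}$ or less, and I allow
$2\times10^{-4}$.
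\end{itemize}
In quadrature these give 1.48~s. They replace the 1.36~s that
$\delta_{NS,E}$ contributes to the survey's total error of 1.85~s, which
becomes 1.94~s. Adding the error of $\DRV$ leads to Eq.~(\ref{main}).

The result agrees with $|V_{ud}|=0.97403(42)$ from the most precise neutron
experiments~\cite{Novario}. The shift also has the sign, and roughly the
size, of the gap between the two fits of Novario {\it et al.} I have not
repeated those fits, but section 3.3 speaks against averaging them.

\subsection{The future}

The error in Eq.~(\ref{main}) relies on the survey's assessment of
$\delta_C$ and of the energy-independent $\delta_{NS}$. If the contact-term
error of Ref.~\cite{Novario} is added, the result is $|V_{ud}|=0.9743(7)$.
A calculation of these contact terms is therefore the most urgent task. The
constants $c$ and $b$ can be obtained from existing many-body wave functions
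with the operator of section 3.2. The positron mass can be restored with the
results of Ref.~\cite{CM}, and the $Z$-independent terms of order $\alpha^2$
are now known~\cite{alpha2}. The recoil terms need a new calculation.

\section{Radiative corrections of order $Z\alpha^2$}

For $ER\ll1$ the rate is the product of a long-distance factor, in which the
nuclei are static point charges, and a short-distance factor, in which the
lepton momenta and masses vanish~\cite{EFT,HP}. Both are renormalized here in
the $\overline{\rm MS}$ scheme at a scale $\mu$, and
$\hat\mu=\mu e^{\gamma_E}$.

\subsection{Long distances}

For a massless positron the terms $(Z\alpha)^n$ sum to the Fermi
function~\cite{Cao,HP}
\begin{equation}
F(Z,E)=\frac{8\eta}{1+\eta}\,
\frac{|\Gamma(\eta+iZ\alpha)|^2}{\Gamma(2\eta+1)^2}\,
e^{-\pi Z\alpha}\left(\frac{2E}{\hat\mu}\right)^{2\eta-2},
\qquad \eta=\sqrt{1-Z^2\alpha^2},
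\end{equation}
whose expansion is
\begin{equation}
\ln F=-\pi Z\alpha+Z^2\alpha^2\left[\frac{11}{4}-\frac{\pi^2}{6}
-\ln\frac{2E}{\mu}\right]+O(Z^4\alpha^4).
\label{lnF}
\end{equation}
Now include all real and virtual photons, but leave out closed electron
loops. The rate is proportional to
$\int_0^{E_0}d\omega\,\omega^2(E_0-\omega)^2\,\Phi(Z,\omega)$, where $\omega$
is the energy of the positron plus photons and $\Phi=1$ for $\alpha=0$. To
all orders,
\begin{equation}
\Phi(Z,\omega)=e^{-\pi\alpha(2Z+1)}\,\Phi(-Z-1,\omega).
\label{refl}
\end{equation}
The symmetry of the anomalous dimension under $Z\to-Z-1$ is
known~\cite{HP}. Equation (\ref{refl}) extends it to the rate, including the
constant terms.

To derive it, note that $\omega^2\Phi$ is the spectral function of a
Euclidean correlator $G_{i\to f}(\tau)$. A straight Wilson line has charge
$Q_f=Z$ for a time $\tau$ and $Q_i=Z+1$ otherwise, and a lepton propagator
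joins the two junctions. The expectation value is divided by that of the
unbroken line of charge $Q_i$. The photon integral is Gaussian, so this
division turns the unbroken line into a classical Coulomb field. What remains
is a gauge-invariant object in that field, namely a finite segment of unit
charge closed by the propagator.

Massless QED without electron loops is conformally invariant for
gauge-invariant quantities~\cite{BJ}. The junction is the operator of lowest
dimension $D$ with its quantum numbers, so it transforms covariantly and
$G_{i\to f}=g_{i\to f}\,\tau^{-2D}$. Map the line onto a circle, with two
arcs of charges $Q_i$ and $Q_f$ whose ends are a distance $\ell$ apart. Let
$N$ be the undivided expectation value of this configuration, and $W(Q)$
that of a uniform circle. Covariance gives
$N/W(Q_i)=g_{i\to f}\,\ell^{-2D}$.

The same circle can instead be opened at a point of the other arc. It then
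describes the inverse transition, and
$N/W(Q_f)=g_{f\to i}\,\ell^{-2D}$. Both correlators contain the same
junction operator and its conjugate, so their renormalization factors agree.
Positivity of the spectral functions excludes a relative phase. Hence
$g_{i\to f}/g_{f\to i}=W(Q_f)/W(Q_i)$.

For the uniform circle,
\begin{equation}
\ln W(Q)=-\frac{\alpha Q^2}{2\pi}\oint\!\!\oint\frac{dx\cdot dy}{(x-y)^2}
=-\alpha Q^2\int_0^{2\pi}d\theta
\left[\frac{1}{4\sin^2(\theta/2)}-\frac12\right]=\pi\alpha Q^2 .
\end{equation}
The first term in the bracket is a pure linear divergence and is absorbed in
the nuclear mass. Finally, charge conjugation turns the inverse transition,
$Z\to Z+1$ with an electron, into $-Z\to-Z-1$ with a positron. This gives
Eq.~(\ref{refl}). The finite value of the circular loop is familiar from
Ref.~\cite{circle}, and a similar relation between spectral asymmetry and
entropy occurs for quantum impurities~\cite{Parcollet}.

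At order $\alpha^n$, $\ln\Phi$ is a polynomial in $Z$ of degree at most $n$,
whose $Z^n$ term is that of $\ln F$. By Eq.~(\ref{refl}),
$\ln\Phi+\pi\alpha\bar Z$ is even in the mean charge $\bar Z=Z+\frac12$.
Therefore
\begin{equation}
\ln\Phi(Z,\omega)=\ln F(\bar Z,\omega)
+\sum_{k\ge1}\alpha^kH_k(\bar Z^2\alpha^2,\omega)
\end{equation}
with power series $H_k$. The sum contains no term $Z^{2n-1}\alpha^{2n}$. All
such terms of $\ln\Phi$, that is $Z\alpha^2$, $Z^3\alpha^4$ and so on, follow
from the Fermi function at the mean charge.

In particular, $Z^2$ in Eq.~(\ref{lnF}) becomes $Z(Z+1)$. With the
electron-loop term taken from Ref.~\cite{Cao}, the long-distance part of
$\delta_2$ is
\begin{equation}
\delta_2^{\rm long}=Z\alpha^2\left[\frac{11}{4}-\frac{\pi^2}{6}
-\ln\frac{2E}{\mu}\right]
+Z\alpha^2\left[\frac89-\frac23\ln\frac{2E}{m}\right].
\label{long}
\end{equation}
Here $\omega$ has been renamed $E$, since both have the same lowest-order
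spectrum. Equation (\ref{long}) coincides with the explicit two-loop result,
Eq.~(21) of Ref.~\cite{Cao}, which was confirmed in Ref.~\cite{CM}. This
checks Eq.~(\ref{refl}), and it also means that the numbers of section 2 do
not rest on the conformal argument alone.

\subsection{Short distances}

Treat the nucleons as static, with four-velocity $v$. This neglects recoil,
and nuclear excitation energies compared with $1/R$. Photons exchanged
between nucleons belong to the nuclear Hamiltonian. Diagrams without a
spectator proton belong to the single-nucleon coupling. For the remaining
diagrams of order $\alpha^2$, the correction to the Fermi operator is that of
an electrostatic field in which the decaying nucleon has the constant charge
$\frac12$.

Diagrams with two photons from spectators are already electrostatic. The
others contain one loop and one spectator photon, of polarization $v$ and
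momentum $q$, with $v\cdot q=0$. The massless lepton line carries an even
number of Dirac matrices, so the amplitude multiplies the lepton spinor by
\begin{equation}
A(q^2)+B(q^2)\,(\gamma\cdot q)(\gamma\cdot v).
\end{equation}
The $B$ term is a polar vector in the nuclear coordinates and has no matrix
element between $0^+$ states. The $A$ term is the part that is even under
$v\to-v$. (The same reflection is used for the long-distance amplitude in
Ref.~\cite{Cao}.)

The spectator vertex is odd in $v$. The lepton self-energy, the lepton vertex
correction and the vacuum polarization contain no other $v$, so they
contribute only to $B$. The decaying proton has the charge
$\theta(-t)=\frac12-\frac12\,{\rm sign}\,t$. For a photon of momentum $l$,
the second term gives a vertex proportional to the principal value of
$v^\mu/(v\cdot l)$. This is even in $v$ and again contributes only to $B$.
The constant $\frac12$ gives $v^\mu\delta(v\cdot l)$, which is odd. It alone
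contributes to $A$, which proves the statement.

It remains to solve the electrostatic problem. Let $q_j=1$ for spectator
protons, 0 for spectator neutrons and $\frac12$ for the decaying nucleon, and
put
\begin{equation}
V({\bf x})=\alpha\sum_j\frac{q_j}{|{\bf x}-{\bf x}_j|},\qquad
\phi({\bf x})=\alpha\sum_jq_j|{\bf x}-{\bf x}_j|,\qquad \nabla^2\phi=2V .
\end{equation}
Iterating the zero-energy equation
$(-i\boldsymbol\sigma\cdot\nabla+V)\psi=0$ gives
$\psi=(1-\frac i2\boldsymbol\sigma\cdot\nabla\phi+\psi_2+\dots)\psi_0$, with
\begin{equation}
-2\nabla^2\psi_2=\nabla\cdot(V\nabla\phi)
+i\boldsymbol\sigma\cdot(\nabla V\times\nabla\phi).
\end{equation}
The last term does not correct the Fermi operator. It can act only through
the axial current and a correlation of spins with positions, and it vanishes
in the models used here. The relative change $s$ of the rate is twice the
scalar part of $\psi_2$ at the decaying nucleon, so
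\begin{equation}
\nabla^2s=-\nabla\cdot(V\nabla\phi).
\label{poisson}
\end{equation}

For charges at ${\bf y}$ and ${\bf z}$, let $r_1=|{\bf x}-{\bf y}|$,
$r_2=|{\bf x}-{\bf z}|$, $d=|{\bf y}-{\bf z}|$ and
$\cos\theta=(r_1^2+r_2^2-d^2)/(2r_1r_2)$. Differentiation gives
\begin{gather}
\nabla\cdot\frac{\nabla r_2}{r_1}=\frac{2}{r_1r_2}-\frac{\cos\theta}{r_1^2},
\qquad \nabla^2\ln(r_1+r_2+d)=\frac1{r_1r_2},\nonumber\\
\nabla^2\,\frac{r_2-d}{r_1}=\frac2{r_1r_2}-\frac{2\cos\theta}{r_1^2}.
\label{ids}
\end{gather}
The first expression is the second plus half the third. After
symmetrization, Eq.~(\ref{poisson}) is therefore solved by
$s=\alpha^2\sum_{j,k}q_jq_k\,K({\bf x};{\bf x}_j,{\bf x}_k)$, with
\begin{equation}
K=-\ln\frac{\hat\mu(r_1+r_2+d)}{2}+\frac12
-\frac14\left(\frac{r_2-d}{r_1}+\frac{r_1-d}{r_2}\right).
\label{K}
\end{equation}

A solution of logarithmic growth is unique up to a constant. The constant is
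fixed at large distance $r$, where the two charges merge. In $3-2\varepsilon$
dimensions a unit charge has $V=\alpha Cr^{2\varepsilon-1}$, with
\begin{equation}
C=\left(\frac{\mu^2e^{\gamma_E}}{4}\right)^{\varepsilon}
\frac{\Gamma(\frac12-\varepsilon)}{\sqrt\pi}
=1+2\varepsilon\ln\hat\mu+O(\varepsilon^2).
\end{equation}
Then $\phi'=\alpha Cr^{2\varepsilon}$, and $s'=-V\phi'$ gives
$s=-\alpha^2C^2r^{4\varepsilon}/(4\varepsilon)$. Dimensional analysis allows
no added constant. Subtracting the pole leaves $-\alpha^2\ln\hat\mu r$, which
is the large-distance limit built into Eq.~(\ref{K}).

Two special cases are needed. If both photons come from one spectator at
distance $r$, then $d=0$. If one comes from the decaying nucleon, then
$r_1=0$, and $(r_2-d)/r_1$ is odd in the direction of approach and drops out.
Thus
\begin{equation}
K({\bf x};{\bf z},{\bf z})=-\ln\hat\mu r,\qquad
K({\bf x};{\bf x},{\bf z})=-\ln\hat\mu r+\tfrac34 .
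\label{special}
\end{equation}
The second case occurs twice, with weight $\frac12$ each time. The two-body
part of $s$ is therefore $\alpha^2(\frac34-2\ln\hat\mu r)$ per spectator
proton.

The logarithms agree with the potentials of Refs.~\cite{EFT,CW}, whose
additive constants are kept in a separate matching coefficient. The rational
term printed in Eq.~(22) of Ref.~\cite{CW} is, relative to the logarithm,
twice that of Eq.~(\ref{K}). The identities (\ref{ids}) require the
coefficient given here.

As a check, take a uniform sphere of unit charge, set $R=\hat\mu=1$ and omit
the powers of $\alpha$. Outside, $V=1/r$ and $\phi'=1-1/(5r^2)$. Inside,
$V=(3-r^2)/2$ and $\phi'=r-r^3/5$. Integrating $s'=-V\phi'$ inwards gives
\begin{equation}
s(r)=\frac7{15}-\frac{3r^2}{4}+\frac{r^4}{5}-\frac{r^6}{60},\qquad r\le1 .
\label{sphere}
\end{equation}
At $\hat\mu=1/R$, $F$ is the conventional Fermi function $F_0$ times
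$1-Z^2\alpha^2/4$. The central value thus gives the coefficient
$7/15-1/4=13/60$, and averaging over the volume adds $-233/630$. These are
the known $Z^2\alpha^2$ coefficients of the finite-size factor $L_0$ and of
the shape factor~\cite{Hayen}.

\subsection{Comparison with the traditional formula}

Let the decay take place at the centre, and let the $Z$ spectators form a
fixed cloud. The cloud alone is already contained in $f$. By
Eq.~(\ref{special}), its interference with the half charge is
\begin{equation}
\delta_2^{\rm short}=Z\alpha^2\left[\tfrac34-\langle\ln\hat\mu r\rangle\right],
\label{centre}
\end{equation}
averaged over the cloud. The constant can be verified without
Eq.~(\ref{K}). A shell of unit radius has $V=1$ and $\phi'=2r/3$ inside, and
$V=1/r$ and $\phi'=1-1/(3r^2)$ outside. Its cross term in $\int V\phi'\,dr$
with a central charge $\frac12$, less the logarithm, is
$\frac12(\frac53-\frac16)=\frac34$.

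In the sum of Eqs.~(\ref{long}) and (\ref{centre}) the scale cancels.
Leaving aside the vacuum polarization bracket, the sum is
\begin{equation}
Z\alpha^2\left[\frac72-\frac{\pi^2}{6}-\gamma_E-\langle\ln2Er\rangle\right].
\label{new}
\end{equation}
The traditional result, with $M$ the nucleon mass, is~\cite{Sirlin,Hayen}
\begin{equation}
\delta_2^S=Z\alpha^2\left[\ln\frac Mm-\frac53\ln\frac{2E}m+\frac{43}{18}
+\Big(1-\gamma_E-\langle\ln Mr\rangle\Big)\right]+\hbox{recoil terms},
\end{equation}
where the recoil terms vanish for $MR\to\infty$. Removing the same vacuum
polarization bracket leaves, in that limit,
\begin{equation}
Z\alpha^2\left[\frac52-\gamma_E-\langle\ln2Er\rangle\right].
\label{old}
\end{equation}

Equations (\ref{new}) and (\ref{old}) describe the same quantity, the term
not contained in the product of the Fermi function and the order-$\alpha$
correction. Neither contains a regulator. Their difference,
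$(\pi^2/6-1)Z\alpha^2$, is the same for every charge distribution and cannot
be a matter of scheme. I have not traced it to a particular step of
Ref.~\cite{Sirlin}. Equation (\ref{new}), however, rests on a long-distance
constant obtained in three separate calculations and on the elementary
integral above.

For a uniform sphere $\langle\ln(r/R)\rangle=-1/3$, and the two expressions
give $c=13/12$ and $c_S=1/12+\pi^2/6$ in Eq.~(\ref{d2}). At the scale
$\mu=\sqrt{10}/R$ of Ref.~\cite{Cao}, the static short-distance term is
$Z\alpha^2(c-\gamma_E-\ln\sqrt{10})$, which happens to be almost zero for
$c=c_S$. This is why the term tabulated there measures mainly the recoil
corrections.

\subsection{The nuclear matrix element}

In a real nucleus, $s$ is averaged with the Fermi operator
$T^-=\sum_i\tau_i^-$ between the parent and daughter states. Let $w$ be the
normalized transition density, and let $\rho_i$ and $\rho_f=Z\rho$ be the two
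charge densities. Assigning charge $\frac12$ to the decaying nucleon amounts
to taking half the anticommutator of $T^-$ with the charge density operator,
while the commutator gives $w$. Isospin symmetry implies
$T^-|i\rangle=\sqrt2|f\rangle$ and $\langle f|T^-=\sqrt2\langle i|$. It
follows that $w=\rho_i-\rho_f$, a known relation~\cite{Seng}, and that the
average source of $V$ is
\begin{equation}
\tfrac12(\rho_i+\rho_f)=Z\rho+\tfrac12w .
\label{mean}
\end{equation}
The mean charge thus governs short distances as well.

Write $K(w;\rho_1,\rho_2)$ for Eq.~(\ref{K}) at $\hat\mu=1/R$, averaged over
three densities. Up to terms of order $Z^0\alpha^2$, the constant $c$ is
defined by
\begin{equation}
\langle s\rangle=\alpha^2\left[-Z(Z+1)\ln\hat\mu R+Z^2K(w;\rho,\rho)+Zc\right].
\end{equation}
The $Z^2$ terms are part of $f$. The terms linear in $Z$, added to
Eq.~(\ref{long}), give Eq.~(\ref{d2}).

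The correction of first order in the lepton energies is~\cite{EFT,Wu}
\begin{equation}
\alpha\left(\frac{4E}3+\frac{E_0}6+\frac{m^2}{2E}\right)
\Big\langle\sum_jq_j|{\bf x}-{\bf x}_j|\Big\rangle .
\end{equation}
For $m\to0$ the bracket averages to $5E_0/6$ over the spectrum. The
contribution of the fixed density $Z\rho$ is again part of $f$, and the rest
defines $b\,\alpha RE_0$.

In the rigid limit the charge distribution is Eq.~(\ref{mean}), wherever the
decay occurs. Then
\begin{equation}
c=K(w;\rho,w),\qquad
b=\frac{5}{12R}\,\langle|{\bf x}-{\bf y}|\rangle_{ww}.
\end{equation}
In the independent limit the half charge stays at the decay point, and each
of the $Z$ spectators is distributed independently with density $\rho$. There
are $Z(Z-1)$ ordered spectator pairs and $Z$ two-body terms, so
\begin{equation}
c=\frac34-2\Big\langle\ln\frac{|{\bf x}-{\bf y}|}{R}\Big\rangle_{w\rho}
-K(w;\rho,\rho),\qquad b=0 .
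\end{equation}
The Pauli principle removes spectator charge from the vicinity of the
decaying proton and partly screens the half charge. A real nucleus is
therefore expected to lie between the two limits.

Take $\rho$ uniform and $R=1$, and let $u=|{\bf x}-{\bf y}|/2$. For decay in
the volume, $w=\rho$, and Eq.~(\ref{sphere}) gives
$K(w;\rho,\rho)=K(w;\rho,w)=61/630$. The distribution of $u$ is
$24u^2-36u^3+12u^5$. The mean distance is thus $36/35$, and the mean of its
logarithm is $\ln2-3/4$.

For decay at the surface, only the exterior solution is needed. There a
density of mean square radius $\langle r^2\rangle$ has
$\phi'=1-\langle r^2\rangle/(3r^2)$, which gives
$K(w;\rho_1,\rho_2)=-(\langle r^2\rangle_1+\langle r^2\rangle_2)/12$. Hence
$K(w;\rho,\rho)=-1/10$ and $K(w;\rho,w)=-2/15$. Between a surface point and a
volume point, $u$ has the distribution $12u^2(1-u)$, so the mean logarithm of
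the distance is $\ln2-7/12$. Two surface points are on average $4/3$ apart.
These values give Table~\ref{models}.

\section{$|V_{us}|$ from kaon decays and the unitarity sum}

Semileptonic kaon decays determine $|V_{us}|$, and the ratio of leptonic kaon
and pion decays determines $|V_{us}/V_{ud}|$~\cite{CCHM}. The two results
agree poorly, and the Particle Data Group enlarges the error of their
average~\cite{PDG}. Table~\ref{sum} shows $\Delta$ for each choice, with
$|V_{ub}|^2=1.5\times10^{-5}$.

\begin{table}[ht]
\centering
\caption{Deviation $\Delta$ from first-row unitarity.}
\label{sum}
\medskip
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|}
\hline
Kaon input & $|V_{ud}|$ of Ref.~\cite{HT} & $|V_{ud}|$ of Eq.~(\ref{main})\\
\hline
$K_{\ell3}$: $|V_{us}|=0.22330(53)$ & 0.00197(65) & 0.00083(67)\\
$K_{\mu2}/\pi_{\mu2}$: $|V_{us}/V_{ud}|=0.23108(51)$ & 0.00121(67) & 0.00000(69)\\
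average: $|V_{us}|=0.22431(85)$ & 0.00152(71) & 0.00038(73)\\
\hline
\end{tabular}
\end{table}

The largest deviation, that with $K_{\ell3}$ data, falls from $3.0\,\sigma$
to $1.2\,\sigma$. The disagreement between the two kinds of kaon decay is
essentially unaffected and still needs an explanation.

\section{Conclusion}

For static nucleons and a fast positron, the photonic $Z\alpha^2$ correction
to the Fermi transition is the Coulomb effect of the mean of the initial and
final charges. At long distances the same rule fixes the terms
$Z^{2n-1}\alpha^{2n}$ in the logarithm of the spectrum for every $n$. The
formula in use since 1987 exceeds the result by $(\pi^2/6-1)Z\alpha^2$, and
placing the decay at the centre of the nucleus adds an estimated error of the
same sign and similar size.

With these terms revised, the superallowed data give $|V_{ud}|=0.97432(32)$
and $\Delta=0.0004(7)$. If the contact-term error of Ref.~\cite{Novario} is
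included, $\Delta=0.0004(14)$. In either case the first row is consistent
with unitarity, and the agreement comes from a shift of the central value.

\end{document}
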